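\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cD}{\mathcal{D}}

\begin{document}

\begin{center}
{\large\bf THE QUERY COMPLEXITY OF SAMPLING AND INTEGRATION\\[2pt]
FOR UNCONDITIONAL CONVEX BODIES\\[2pt]
AND LOG-CONCAVE FUNCTIONS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quotation}
\noindent{\it Abstract:}
Sampling a general convex body in $\R^d$ needs nearly $d^2$ membership queries, and the best known algorithms for its volume use at least of order $d^3/\varepsilon^2$ queries to reach relative error $\varepsilon$. We determine the complexity of both problems, up to logarithmic factors, for unconditional bodies and unconditional log-concave functions, that is, those invariant under sign changes of the coordinates. We show that (i)~$\tO(d)$ queries suffice for sampling, with no warm start and no rounding assumption, (ii)~$\tO(d^2/\varepsilon^2)$ queries suffice for the volume or the normalizing constant, and (iii)~both bounds are optimal. The algorithms rest on a Markov chain that raises a random coordinate until it meets the boundary, and then lowers a coordinate chosen according to the normal vector there. On the positive part of every unconditional body, this chain contracts the Kullback-Leibler divergence by the factor $1-1/d$, which is sharp. The Gibbs sampler can be slower by a factor of order $d$.

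\vspace{9pt}
\noindent{\it Key words and phrases:}
Bridge sampling, cone measure, convex corner, entropy contraction, Knothe map, membership oracle, volume.
\end{quotation}

\section{Introduction}
\label{sec:int}

Let $F$ be an integrable log-concave function on $\R^d$, available only through an oracle that returns $F(x)$ at any requested point $x$. When $F$ is the indicator of a convex body, this is a membership oracle. Two tasks are basic in this model. One is to draw a point whose law is within total variation (TV) distance $\varepsilon$ of the density $F/Z$, where $Z=\int F(x)\,dx$. The other is to estimate $Z$ with relative error $\varepsilon$. Dyer, Frieze and Kannan (1991) showed that polynomially many queries suffice for convex bodies, and finding the optimal polynomials has been a central problem since then.

Write $\tO(\cdot)$ for a bound that ignores logarithmic factors. For a well-rounded body, Cousins and Vempala (2018) estimate the volume with $\tO(d^3/\varepsilon^2)$ queries. A general body must first be rounded (Jia et al., 2026; Liu et al., 2026), and Kook and Vempala (2025) treat log-concave functions. For sampling from a cold start, the best bound known to us is $\tO(d^{5/2})$ (Kook and Vempala, 2026b). In the other direction, Rademacher and Vempala (2008) proved a nearly quadratic lower bound for the volume, and Vempala (2026) proved that even a single sample needs $\Omega(d^2/\log^2d)$ queries.

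This article concerns {\it unconditional} functions, those with $F(\pm x_1,\dots,\pm x_d)=F(x)$ for all choices of signs. They form a classical class in convex geometry (Bobkov and Nazarov, 2003; Klartag, 2009). It contains the unit balls of all monotone norms and the priors associated with many sparsity penalties. After reflection in the coordinate hyperplanes, it also contains every downward closed convex subset of the positive orthant. Exact volume computation is already \#P-hard in this class (Dyer and Frieze, 1988). We are not aware of earlier query bounds for the whole class that improve on the general ones above.

We settle both tasks for this class, up to logarithmic factors. (i)~We give a sampler that uses $O(d\log^2(d/\varepsilon))$ queries for bodies and $O(d\log^3(d/\varepsilon))$ queries for functions. Its only preprocessing is a rescaling of the axes, whose cost is doubly logarithmic in the aspect ratio. (ii)~We estimate $Z$ with $\tO(d^2/\varepsilon^2)$ queries. (iii)~We prove that $d-2$ queries are necessary for the first task, and $d^2/\varepsilon^2$, up to logarithmic factors, for the second. The bounds in (i) and (ii) improve the general ones by factors of about $d^{3/2}$ and $d$, respectively. The bound in (i) is also smaller by about $d$ than the general lower bound of Vempala (2026). His hard instances are symmetric parallelepipeds, which are unconditional in an unknown basis. Thus it is essential that the axes are known.

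It is natural to use coordinate moves for such targets. The standard chain of this kind is the Gibbs sampler, also called coordinate hit-and-run. For its convergence on convex bodies, see Laddha and Vempala (2023), Kook and Vempala (2026a) and Fernandez (2026). Chen et al.\ (2026) showed that it mixes in $O(d\log d)$ steps on the simplex. For smooth, strongly log-concave targets, Ascolani, Lavenant and Zanella (2024) proved an entropy contraction whose rate depends on the condition number. However, as shown in Section~\ref{sec:exam}, the Gibbs sampler has spectral gap $O(d^{-2})$ on a simple body in our class. We therefore use a different chain, which can trade one coordinate against another at the boundary.

The analysis of this chain adapts Gromov's (1986) proof of the isoperimetric inequality, which is based on the triangular map of Knothe (1957). The idea of using triangular maps to prove entropy contraction for a coordinate chain is due to Ascolani, Lavenant and Zanella (2024), and theirs is the closest earlier work in method. Our chain is designed so that the boundary term in Gromov's argument is exactly an integral against its boundary law. As a result, no smoothness or condition number enters.

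Section~\ref{sec:chain} sets up the problem and defines the chain. The algorithms and the lower bounds are stated in Section~\ref{sec:main}. Section~\ref{sec:exam} has examples, and Section~\ref{sec:disc} has concluding remarks. All proofs are in the supplementary material that follows the main text.

\section{Convex corners and a coordinate Markov chain}
\label{sec:chain}

Throughout, $d\ge2$, $0<\varepsilon\le1/2$, $\R_+=[0,\infty)$, and $|K|$ denotes volume. Inequalities, powers, logarithms and exponentials of vectors are taken coordinatewise, $e_i$ is the $i$th unit vector, and $\one=(1,\dots,1)$. Oracles and real arithmetic are exact.

A {\it convex corner} is a compact convex set $K\subset\R_+^d$ with nonempty interior such that $0\le x\le y\in K$ implies $x\in K$. Convex corners are exactly the positive parts of unconditional convex bodies. A {\it monotone potential} is a convex, lower semicontinuous function $V:\R_+^d\to[0,\infty]$ that is nondecreasing in every coordinate, has $V(0)=0$, and satisfies
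\begin{equation}
\label{eq:rR}
[0,r]^d\subset\{V\le1\}\subset[0,R]^d
\end{equation}
for given numbers $0<r\le R$. A convex corner $K$ corresponds to the potential that is $0$ on $K$ and $\infty$ elsewhere.

If $F$ is unconditional, log-concave and upper semicontinuous with $0<\int F<\infty$, then the restriction of $\log\{F(0)/F\}$ to $\R_+^d$ is a monotone potential for some $r$ and $R$. A sample from $F$ is obtained by attaching random signs to a sample from $e^{-V}$, and $\int F=2^dF(0)\int e^{-V}$. We therefore work on $\R_+^d$, and from now on write $Z=\int_{\R_+^d}e^{-V}$.

Let $\Lambda=\log\{2+\log(R/r)\}$. For each $i$, bisection on the logarithmic scale finds, with $O(\Lambda)$ queries, a number $b_i$ such that $V(b_ie_i/2)\le1<V(b_ie_i)$. After the $i$th coordinate is divided by $b_i$, convexity and monotonicity give
\begin{equation}
\label{eq:norm}
[0,1/(2d)]^d\subset\{V\le1\}\subset[0,1]^d .
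\end{equation}
Since $V$ is convex and $V(0)=0$, the second inclusion implies
\begin{equation}
\label{eq:tail}
V(x)\ge\|x\|_\infty\quad\mbox{whenever }\|x\|_\infty>1 .
\end{equation}

\subsection{The raise-and-lower chain}

Let $K$ be a convex corner, $\pi$ the uniform law on $K$, and $G(x)=\inf\{t>0:x\in tK\}$ its gauge. The function $G$ is convex, positively homogeneous and nondecreasing. The interior and the upper boundary of $K$ are
\[
K^\circ=\{x\in(0,\infty)^d:G(x)<1\},\qquad S=\{z\in(0,\infty)^d:G(z)=1\}.
\]
The {\it cone measure} $\sigma$ is the law of $X/G(X)$ for $X\sim\pi$. At $\sigma$-almost every $z\in S$, the gauge is differentiable, and by Euler's identity the numbers
\begin{equation}
\label{eq:p}
p_j(z)=z_j\,\partial_jG(z),\qquad j=1,\dots,d,
\end{equation}
form a probability vector. For $x\in K^\circ$, let $\tau_i(x)$ be the point of $S$ reached from $x$ by increasing the $i$th coordinate. One step of the chain from $x$ has two parts.
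\begin{enumerate}
\item[] {\bf Raise:} Choose $I$ uniformly from $\{1,\dots,d\}$ and set $z=\tau_I(x)$.
\item[] {\bf Lower:} Choose $J$ with probabilities \eqref{eq:p}, and multiply $z_J$ by an independent uniform variable $U$ on $(0,1)$.
\end{enumerate}
We denote the two kernels by $\cU$ and $\cD$, and put $P=\cU\cD$. Always taking $J=I$ would give the Gibbs sampler. Like the shake-and-bake algorithms of Boender et al.\ (1991), the chain uses the normal vector to choose a direction at the boundary.

\section{Sampling, integration and lower bounds}
\label{sec:main}

\subsection{Entropy contraction}

Let $\KL(\mu\|\pi)$ denote the Kullback-Leibler divergence. All of our upper bounds follow from the next result.

\begin{theorem}
\label{thm:ent}
For every convex corner $K$, we have $\pi\cU=\sigma$ and $\sigma\cD=\pi$, and $P$ is reversible with respect to $\pi$. Every probability measure $\mu$ with $\KL(\mu\|\pi)<\infty$ satisfies
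\begin{equation}
\label{eq:ent}
\KL(\mu P\|\pi)\le\KL(\mu\cU\|\sigma)\le\Big(1-\frac1d\Big)\KL(\mu\|\pi).
\end{equation}
\end{theorem}

For the cube, the second inequality in \eqref{eq:ent} is the entropy form of the inequality of Loomis and Whitney (1949). Under \eqref{eq:norm}, the uniform law on $[0,1/(2d)]^d$ has divergence at most $d\log(2d)$ from $\pi$. By Pinsker's inequality, $O(d\log(d/\varepsilon))$ steps from this cold start give TV error at most $\varepsilon$.

\subsection{Uniform sampling with a membership oracle}

The lowering step uses the normal vector, which would cost about $d$ queries to compute by finite differences. However, the chain needs only one random index with law $p(z)$. Enlarge the coordinates of $z$ one after another by the same small factor. The gauge then increases monotonically, and the $j$th coordinate accounts for approximately the fraction $p_j(z)$ of the increase. Hence $J$ can be found by a binary search for the coordinate at which the gauge crosses a random threshold.

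Because $G$ need not be smooth, we also perturb the points slightly at random. This way of controlling finite differences of a convex function is taken from Lee, Sidford and Vempala (2018). The complete algorithm is in Section~\ref{sec:pf2}.

\begin{theorem}
\label{thm:body}
Suppose that a convex corner $K$ with $[0,r]^d\subset K\subset[0,R]^d$ is given by a membership oracle. With $O(d\log^2(d/\varepsilon)+d\Lambda)$ queries, one can generate a point of $K$ whose law is within TV distance $\varepsilon$ of the uniform law. The algorithm uses $O(d)$ arithmetic operations per query.
\end{theorem}

\subsection{Log-concave densities}

We reduce sampling from $e^{-V}$ to a few uniform draws in dimension $2d+1$. Let $m=d+1$, and for $t>0$ define the convex corner
\begin{equation}
\label{eq:Kt}
K_t=\Big\{(x,y)\in\R_+^d\times\R_+^m:V(x)+\sum_{i=1}^my_i\le t\Big\}.
\end{equation}
Start from $L_0=0$. Given $L_k$, draw $\Gamma$ from the Gamma$(m,1)$ law and set $t=L_k+\Gamma$. Then draw $(X_{k+1},Y)$ uniformly from $K_t$, and set $L_{k+1}=t-\sum_iY_i$.

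This is a slice sampler with $m$ slack variables. For the ordinary slice sampler and rotationally invariant targets, Natarovskii, Rudolf and Sprungk (2021) obtained the Wasserstein contraction rate $d/(d+1)$. With the slack variables, the levels $L_k$ contract at rate $1/2$.

\begin{theorem}
\label{thm:fun}
Let $V$ be a monotone potential.
\begin{enumerate}
\item[(a)] The law of $X_{k+1}$ is within TV distance $(d+1)2^{-k}$ of the density $e^{-V}/Z$.
\item[(b)] With $O(d\log^3(d/\varepsilon)+d\Lambda)$ evaluations of $V$, one can generate a point whose law is within TV distance $\varepsilon$ of $e^{-V}/Z$.
\end{enumerate}
\end{theorem}

\subsection{Estimation of normalizing constants}

We estimate $Z$ by importance sampling from a sequence of proposal densities, chosen so that each can be sampled by Theorem~\ref{thm:body} or \ref{thm:fun}. Assume \eqref{eq:norm}. For $y\in\R^d$ and $a>0$, let
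\[
H(y)=\sum_{i=1}^dy_i-V(e^y),\qquad Z(a)=\int_{\R^d}e^{aH(y)}dy,\qquad q_a=e^{aH}/Z(a).
\]
Then $Z(1)=Z$. If $Y\sim q_a$, the vector $e^{aY}$ has density proportional to $e^{-V_a}$, where
\begin{equation}
\label{eq:Va}
V_a(u)=aV(u^{1/a}),\qquad\int_{\R_+^d}e^{-V_a(u)}du=a^dZ(a).
\end{equation}
For $a\le1$, the function $V_a$ is again a monotone potential. As $a\to0$, the function $e^{-V_a}$ approaches the indicator of the unit cube.

Following Roy and Evangelou (2018), we measure the spacing of the proposals by the symmetric Kullback-Leibler divergence. Let
\[
a_k=(1+d^{-1/2})^{k-n},\qquad k=0,\dots,n,
\]
where $n=O(\sqrt d\log(d/\varepsilon))$ is the least integer for which $a_0\le\varepsilon^2/(64d^2)$. Consecutive proposals $q_{a_k}$ then have symmetric divergence at most one. The ratio $1+d^{-1/2}$ and the concavity argument behind it go back to Lov\'asz and Vempala (2006).

Put $\Delta_k=a_{k+1}-a_k$ and $N=\lceil4000n/\varepsilon^2\rceil$. Let $A_k$ be the average of $e^{\Delta_kH/2}$ over $N$ draws from $q_{a_k}$, and let $B_k$ be the average of $e^{-\Delta_kH/2}$ over $N$ draws from $q_{a_{k+1}}$, all draws being independent. Our estimator is
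\begin{equation}
\label{eq:est}
\widehat Z=a_0^{-d}\prod_{k=0}^{n-1}\frac{A_k}{B_k}.
\end{equation}
Each factor is the geometric bridge estimator of Meng and Wong (1996), and the product has the paired form used by Huber (2015).

\begin{theorem}
\label{thm:vol}
Let $V$ be a monotone potential. With $O(d^2\varepsilon^{-2}\log^5(d/\varepsilon)+d\Lambda)$ evaluations of $V$, one can compute a number that lies in $[(1-\varepsilon)Z,(1+\varepsilon)Z]$ with probability at least $3/4$. For the volume of a convex corner, $O(d^2\varepsilon^{-2}\log^4(d/\varepsilon)+d\Lambda)$ membership queries suffice.
\end{theorem}

\subsection{Lower bounds}

The lower bounds cited in Section~\ref{sec:int} hide the axes of the body, so they do not apply here. Our hard instances for the volume are products of low-dimensional corners, each carrying many hidden bits. Ge, Lee and Lu (2020) used such a product structure for smooth, strongly log-concave functions.

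\begin{theorem}
\label{thm:low}
There are absolute constants $c,C>0$ such that the following hold for every randomized algorithm that makes at most $Q$ membership queries.
\begin{enumerate}
\item[(a)] If it samples within TV distance $1/4$ from every convex corner with $[0,1]^d\subset K\subset[0,e^{13}]^d$, then $Q\ge d-2$.
\item[(b)] Let $d\ge C\log^3(d/\varepsilon)$. If, with probability at least $3/4$, it estimates to relative error $\varepsilon$ the volume of every convex corner with $[0,1]^d\subset K\subset[0,C\log(d/\varepsilon)]^d$, then
\[
Q\ge\frac{c\,d^2}{\varepsilon^2\log^6(d/\varepsilon)}.
\]
\end{enumerate}
\end{theorem}

Indicators of convex bodies are log-concave, so Theorem~\ref{thm:low} also applies to evaluation oracles. Thus Theorems~\ref{thm:body}, \ref{thm:fun}(b) and \ref{thm:vol} are optimal up to powers of $\log(d/\varepsilon)$ and the preprocessing term. For Theorem~\ref{thm:vol}, this holds throughout the range of $\varepsilon$ allowed in part (b).

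\section{Examples}
\label{sec:exam}

{\bf The cube:} Let $K=[0,1]^d$, and let $\mu$ be uniform on $[0,\delta]^d$, so that $\KL(\mu\|\pi)=d\log(1/\delta)$. Here $J=I$, and $\mu P$ is supported on a set of volume at most $d\delta^{d-1}$. Hence $\KL(\mu P\|\pi)\ge(d-1)\log(1/\delta)-\log d$. Letting $\delta\to0$ shows that the factor $1-1/d$ in Theorem~\ref{thm:ent} cannot be improved.

\medskip
\noindent{\bf A corner on which the Gibbs sampler is slow:} Let $d=2k$ with $k\ge2$, and let
\[
K=\{(x,x')\in\R_+^k\times\R_+^k:\|x\|_\infty+\|x'\|_\infty\le1\}.
\]
Under $\pi$, the statistic $s=\|x\|_\infty$ has the Beta$(k,k+1)$ law, with variance $k/\{2(2k+1)^2\}$. A Gibbs step decreases $s$ only if it selects the largest coordinate of $x$, which has probability $1/(2k)$. The decrease is then at most the gap between the two largest coordinates. This gap is $s$ times a Beta$(1,k-1)$ variable, so its second moment is at most $2/\{k(k+1)\}$.

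By reversibility, the Dirichlet form of $s$ equals the mean square of its decrease, and so is at most $1/\{k^2(k+1)\}$. Dividing by the variance, the spectral gap of the Gibbs sampler is at most $48/d^2$. In contrast, the raise-and-lower chain can raise a coordinate of $x$ and lower the largest coordinate of $x'$ in the same step.

\medskip
\noindent{\bf Overlapping group penalties:} Let $V(x)=\sum_g\lambda_g\|x_g\|_2$, where $\lambda_g>0$ and $g$ ranges over arbitrary subsets that cover $\{1,\dots,d\}$. The normalizing constant of the prior $e^{-V}$ is needed for likelihood inference about the $\lambda_g$, and it does not factorize when the groups overlap. Theorem~\ref{thm:vol} estimates it with $\tO(d^2/\varepsilon^2)$ evaluations of $V$, for any pattern of overlaps. The numbers $V(e_i)$ give the rescaling \eqref{eq:norm} directly, so the bound is also uniform in the $\lambda_g$.

\section{Discussions}
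\label{sec:disc}

For unconditional convex bodies and log-concave functions, the query complexities of sampling and integration are $d$ and $d^2/\varepsilon^2$, up to logarithmic factors. Both upper bounds come from one sharp entropy inequality, which does not use any isoperimetric constant of the target.

Our results do not determine these complexities for general convex bodies. The proof of Theorem~\ref{thm:ent} uses the fact that every coordinate chord of a corner has one endpoint on a known hyperplane, and the lower bound of Vempala (2026) shows that some such structure is necessary. We have not found the optimal powers of $\log(d/\varepsilon)$.

\newpage
\centerline{\bf Supplementary Material}
\setcounter{section}{0}
\renewcommand{\thesection}{S\arabic{section}}

\section{Proof of Theorem 1}

{\bf Invariance and reversibility.} We first show that, for every Borel function $h\ge0$ on $S$ and every $j$,
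\begin{equation}
\label{eq:id}
\int h(\tau_j(x))\,\pi(dx)=d\int_Sh\,p_j\,d\sigma .
\end{equation}
Let $\mathcal A$ be surface measure on $S$. At $\mathcal A$-almost every $z$, the gauge is differentiable, and the outer unit normal $\mathbf n$ satisfies $\mathbf n=\langle z,\mathbf n\rangle\nabla G(z)$. By the formula for the volume of a cone, $d\sigma=\langle z,\mathbf n\rangle\,d\mathcal A/(d|K|)$.

A point $z$ of differentiability lies in $\tau_j(K^\circ)$ if and only if $\partial_jG(z)>0$. Indeed, if $\partial_jG(z)>0$, then lowering $z_j$ slightly gives a point of $K^\circ$. Conversely, if $z=\tau_j(x)$, then $1>G(x)\ge1+\partial_jG(z)(x_j-z_j)$, which forces $\partial_jG(z)>0$.

The set $\tau_j(K^\circ)$ is the graph of a concave function of the other $d-1$ coordinates, and the chord below $z$ has length $z_j$. By Fubini's theorem and the area formula,
\[
\int_Kh(\tau_j(x))\,dx=\int_Sh(z)\,z_j\mathbf n_j\,d\mathcal A=\int_Sh\,p_j\,\langle z,\mathbf n\rangle\,d\mathcal A,
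\]
which is \eqref{eq:id}.

Let $X\sim\pi$, and let $I$ be uniform and independent of $X$. By \eqref{eq:id}, the point $\tau_I(X)$ has law $\sigma$, and given $\tau_I(X)=z$, the index $I$ has law $p(z)$. Given also $I=j$, the coordinate $X_j$ is uniform on $(0,z_j)$. Thus $\cU$ and $\cD$ are the two conditional laws of the pair $(X,\tau_I(X))$. This proves that $\pi\cU=\sigma$, that $\sigma\cD=\pi$, and that $P$ is reversible. The first inequality in \eqref{eq:ent} is then the data processing inequality.

\medskip
\noindent{\bf A functional inequality.} We claim that, for every probability density $f$ with respect to $\pi$ and every Borel function $g\ge0$ on $S$,
\begin{equation}
\label{eq:fi}
\int\Big\{f\prod_{j=1}^d(g\circ\tau_j)\Big\}^{1/d}d\pi\le\int_Sg\,d\sigma .
\end{equation}
Choose an open box $B=(0,b)^d$ that contains $K^\circ\cup S$. Let $\rho$ be a Borel probability density on $B$ that is bounded above and bounded away from zero. We construct the Knothe map $T$ from $\rho$ to $\pi$ at every point of $B$. In particular, it will be defined on $S$.

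Write $x_{<j}=(x_1,\dots,x_{j-1})$. Let $\rho_j(\cdot\mid x_{<j})$ and $\pi_j(\cdot\mid y_{<j})$ be the successive conditional densities, obtained by integrating $\rho$ and $1_{K^\circ}/|K|$ over the later coordinates. Suppose that $y_{<j}$ lies in the projection of $K^\circ$ on the first $j-1$ coordinates. Then $\pi_j(s\mid y_{<j})>0$ exactly when $(y_{<j},s)$ lies in the projection on the first $j$ coordinates, and these $s$ form an open interval with left endpoint $0$. For $x\in B$, define $T_1(x),\dots,T_d(x)$ recursively by
\begin{equation}
\label{eq:kn}
\int_0^{T_j(x)}\pi_j(s\mid T_{<j}(x))\,ds=\int_0^{x_j}\rho_j(s\mid x_{<j})\,ds .
\end{equation}
The right side lies in $(0,1)$. By induction, $T_j(x)$ is well defined and depends only on $x_1,\dots,x_j$, and $T(x)\in K^\circ$ for every $x\in B$. Put
\[
w_j(x)=\frac{\rho_j(x_j\mid x_{<j})}{\pi_j(T_j(x)\mid T_{<j}(x))},\qquad\mbox{so that}\qquad\prod_{j=1}^dw_j(x)=|K|\rho(x).
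\]
For fixed $x_{<j}$, \eqref{eq:kn} says that the increasing map $x_j\mapsto T_j(x)$ pushes $\rho_j$ forward to $\pi_j$. Integrating the function $1/\pi_j$ over $(0,T_j(x))$ with respect to this image measure gives
\[
\int_0^{x_j}w_j(x_{<j},s)\,ds=T_j(x).
\]
Hence the average of $w_j$ over the $j$th coordinate chord with upper endpoint $z$ is $T_j(z)/z_j$. Since $g\circ\tau_j$ is constant on this chord, \eqref{eq:id} yields
\[
\int w_j\,(g\circ\tau_j)\,d\pi=d\int_Sg(z)\,T_j(z)\,\partial_jG(z)\,\sigma(dz).
\]
By convexity and Euler's identity, $\langle\nabla G(z),T(z)\rangle\le G(T(z))\le1$. The inequality of arithmetic and geometric means now gives
\[
\int\Big\{|K|\rho\prod_j(g\circ\tau_j)\Big\}^{1/d}d\pi
\le\frac1d\sum_j\int w_j\,(g\circ\tau_j)\,d\pi
=\int_Sg\,\langle\nabla G,T\rangle\,d\sigma\le\int_Sg\,d\sigma .
\]
For $M>1$, apply this with $\rho=(1-1/M)\min(f,M)1_{K^\circ}/|K|+c_M$, where the constant $c_M>0$ makes $\rho$ a probability density on $B$. Dropping $c_M$ on the left side and letting $M\to\infty$ proves \eqref{eq:fi} by monotone convergence.

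\medskip
\noindent{\bf Contraction.} Let $\nu=\mu\cU$, $f=d\mu/d\pi$ and $g=d\nu/d\sigma$. By data processing, $\KL(\nu\|\sigma)<\infty$, so $\log g$ is $\nu$-integrable. Since $\nu$ is the average of the images of $\mu$ under the maps $\tau_j$, each $\log(g\circ\tau_j)$ is $\mu$-integrable, and the average of their integrals is $\KL(\nu\|\sigma)$. By \eqref{eq:fi} and Jensen's inequality,
\[
0\ge\log\int f^{1/d-1}\prod_j(g\circ\tau_j)^{1/d}\,d\mu\ge-\Big(1-\frac1d\Big)\KL(\mu\|\pi)+\KL(\nu\|\sigma).
\]
This is the second inequality in \eqref{eq:ent}. \qed

\section{Proof of Theorem 2}
\label{sec:pf2}

After $O(d\Lambda)$ queries, we may assume \eqref{eq:norm}. Define $\phi(y)=\log G(e^y)$ on $\R^d$. This function is nondecreasing and satisfies $\phi(y+t\one)=\phi(y)+t$, so it is $1$-Lipschitz for $\|\cdot\|_\infty$.

It is also convex. Indeed, if $\phi(y)=\phi(y')=0$ and $0\le\lambda\le1$, then $e^{\lambda y+(1-\lambda)y'}\le\lambda e^y+(1-\lambda)e^{y'}\in K$, and the general case follows by translation along $\one$. Where $\phi$ is differentiable, $\nabla\phi(y)=p(e^{y-\phi(y)\one})$. One membership query, at $e^{y-t\one}$, decides whether $\phi(y)\le t$.

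We use the parameters
\[
t_*=\big\lceil d\log\{4d\log(4d)/\varepsilon^2\}\big\rceil,\qquad h=\frac{\varepsilon^2}{8d^2},\qquad\eta=\frac{\varepsilon h}{10d^2t_*},
\]
and start from the uniform law $\mu_0$ on $(1/(4d),1/(2d))^d$. Note that $\KL(\mu_0\|\pi)\le d\log(4d)$.

\medskip
\noindent{\bf A perturbed chain.} Let $\xi,\xi'$ be independent and uniform on $(0,1)^d$. From $x\in K^\circ$, the kernel $P_h$ proceeds as follows.
\begin{enumerate}
\item[1.] Choose $I$ uniformly and set $z=\tau_I(x)$.
\item[2.] Set $y=\log z+h\xi$, and move to $e^{y-\phi(y)\one}\in S$.
\item[3.] Draw $J$ from $\nabla\phi(y)$, and multiply the $J$th coordinate by $U$.
\item[4.] Multiply the result coordinatewise by $e^{-h\xi'}$.
\end{enumerate}
Steps 1 and 3 are $\cU$ and $\cD$. Since $y$ has a density, $\nabla\phi(y)$ exists almost surely, whatever the starting point $x$.

If a kernel $W$ and a probability measure $\omega$ satisfy $\omega W\le e^{dh}\omega$, then
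\begin{equation}
\label{eq:pert}
\KL(\mu W\|\omega)\le\KL(\mu W\|\omega W)+dh\le\KL(\mu\|\omega)+dh .
\end{equation}
Step 4 has this property with $\omega=\pi$, because for fixed $\xi'$ it is a linear map of $K$ into $K$ with determinant at least $e^{-dh}$.

Step 2 has it with $\omega=\sigma$. To see this, fix $\xi$ and let $D=\mathrm{diag}(e^{h\xi})$. The image of $\sigma$ is the law of $X/G(X)$ for $X$ uniform on $DK$. As $K\subset DK\subset e^hK$, the law of $X$ is at most $e^{dh}$ times the uniform law on $e^hK$, whose radial image is $\sigma$.

By Theorem~\ref{thm:ent} and \eqref{eq:pert}, $\KL(\mu P_h\|\pi)\le(1-1/d)\KL(\mu\|\pi)+2dh$. Therefore
\[
\KL(\mu_0P_h^{t_*}\|\pi)\le e^{-t_*/d}d\log(4d)+2d^2h\le\varepsilon^2/2 .
\]
By Pinsker's inequality, $\mu_0P_h^{t_*}$ is within TV distance $\varepsilon/2$ of $\pi$.

\medskip
\noindent{\bf The algorithm.} Let $v_k=e_1+\dots+e_k$, with $v_0=0$. The algorithm starts from $\mu_0$ and repeats the following $t_*$ times.
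\begin{enumerate}
\item[$1'$.] Choose $I$ uniformly. By bisection on $[\log x_I,0]$, find $\tilde z$ that agrees with $z=\tau_I(x)$ outside coordinate $I$ and has $|\log\tilde z_I-\log z_I|\le\eta$.
\item[$2'$.] Set $y=\log\tilde z+h\xi$, so that $|\phi(y)|\le\eta+h$. By bisection, find $\tilde\phi\in[\phi(y),\phi(y)+\eta^2]$.
\item[$3'$.] Draw $\theta$ uniformly from $(0,\eta-\eta^2)$. By binary search, find the least $k$ such that $\phi(y+\eta v_k)>\tilde\phi+\theta$, and call it $J$.
\item[$4'$.] Move to the point with logarithm $y-\tilde\phi\one+\{\log\max(U,\eta)\}e_J-h\xi'$.
\end{enumerate}
The sequence $\phi(y+\eta v_k)$ is nondecreasing from $\phi(y)$ to $\phi(y)+\eta$, so $J\in\{1,\dots,d\}$ is well defined. The new point lies in $K^\circ$ because $\tilde\phi\ge\phi(y)$ and $\xi'>0$.

In one iteration, each coordinate of $\log x$ decreases by at most $1+\log(1/\eta)$. Thus the interval in step $1'$ always has length polynomial in $d/\varepsilon$. As $1/\eta$ is also polynomial in $d/\varepsilon$, an iteration uses $O(\log(d/\varepsilon))$ queries, each of which is formed in $O(d)$ operations. This gives the stated cost.

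\medskip
\noindent{\bf Comparison of the two chains.} For every $v\in\R^d$, the laws of $h\xi$ and $v+h\xi$ are within TV distance $\|v\|_1/h$. Start both chains at the same $x$. The vectors $y$ in steps 2 and $2'$ can then be coupled to agree except with probability $\eta/h$.

Given $y$, the threshold $\tilde\phi+\theta$ is uniform on a subinterval of $(\phi(y),\phi(y)+\eta)$ of relative length $1-\eta$. Hence the law of $J$ in step $3'$ is within TV distance $\eta$ of the probability vector
\[
\tilde p_k(y)=\{\phi(y+\eta v_k)-\phi(y+\eta v_{k-1})\}/\eta,\qquad k=1,\dots,d .
\]
Let $r_k=\phi(y+\eta v_k)-\phi(y)-\eta\langle\nabla\phi(y),v_k\rangle$. Then $r_k\ge0$ by convexity, and $\tilde p_k-\partial_k\phi=(r_k-r_{k-1})/\eta$. The function $\langle\nabla\phi,v_k\rangle$ takes values in $[0,1]$. So, for $y$ as in step 2, Fubini's theorem and the TV bound for shifts give
\[
E\,r_k=\int_0^\eta E\,\langle\nabla\phi(y+sv_k)-\nabla\phi(y),v_k\rangle\,ds\le\frac{d\eta^2}{h}.
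\]
The expected TV distance between $\tilde p(y)$ and $\nabla\phi(y)$ is therefore at most $\sum_kE\,r_k/\eta\le d^2\eta/h$.

Next, $\max(U,\eta)=U$ except with probability $\eta$. Finally, replacing $\phi(y)$ by $\tilde\phi$ is a shift of $\ell_1$ norm at most $d\eta^2$, which the perturbation $h\xi'$ absorbs except with probability $d\eta^2/h$.

Each of these five errors is at most $d^2\eta/h$. Thus the two kernels are within TV distance $5d^2\eta/h$, uniformly in $x\in K^\circ$. After $t_*$ iterations, the two laws are within $5t_*d^2\eta/h=\varepsilon/2$, and the output is within $\varepsilon$ of $\pi$. \qed

\section{Proof of Theorem 3}

{\bf Part (a).} Consider the density on triples $(x,y,t)$ proportional to $e^{-t}1\{(x,y)\in K_t\}$. In terms of $\ell=t-\sum_iy_i$, it is proportional to $e^{-\ell}1\{V(x)\le\ell\}\prod_ie^{-y_i}$. Under this law, $x$ has density $e^{-V}/Z$, the variable $t-\ell$ is Gamma$(m,1)$ and independent of $\ell$, and $(x,y)$ given $t$ is uniform on $K_t$. Hence the law of $\ell$ is stationary for the chain $(L_k)$. If $L_k$ has this law, then $X_{k+1}$ has density $e^{-V}/Z$.

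Put $v(\ell)=|\{V\le\ell\}|$ for $\ell>0$. The stationary density is proportional to $e^{-\ell}v(\ell)$. For $\lambda\ge1$, we have $\{V\le\lambda\ell\}\subset\lambda\{V\le\ell\}$, so $v(\ell)/\ell^d$ is nonincreasing. The stationary law is therefore stochastically smaller than Gamma$(d+1,1)$, and its mean is at most $d+1$.

Given $t$, the next level has density proportional to $v(\ell)(t-\ell)_+^{m-1}$. For $t<t'$, the ratio $(t'-\ell)/(t-\ell)$ is increasing in $\ell<t$, so these laws increase stochastically with $t$. Let $\chi(t)$ be their mean. We claim that
\begin{equation}
\label{eq:half}
\chi'(t)\le1/2 .
\end{equation}
Define $M_j(t)=\int_0^tv(\ell)(t-\ell)^j\,d\ell$. Then $\chi=t-M_m/M_{m-1}$, and $M_j'=jM_{j-1}$ for $j\ge1$, so
\begin{equation}
\label{eq:chi}
\chi'=1-m+(m-1)\frac{M_mM_{m-2}}{M_{m-1}^2}.
\end{equation}
The bound we need on the last ratio is a case of a theorem of Borell (1973). We include its short proof.

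Fix $t$. Let $\psi(s)=v(t-s)^{1/d}$ for $0\le s<t$, and $\psi(s)=0$ for $s\ge t$, so that $M_j=\int_0^\infty s^j\psi(s)^d\,ds$. By the Brunn-Minkowski inequality, $\psi$ is concave on $[0,t)$, and it is positive there. For $\psi_0(s)=\alpha(1-s/\beta)_+$, the corresponding moments are
\[
M_j^0=\alpha^d\beta^{j+1}\frac{j!\,d!}{(j+d+1)!}.
\]
Choose $\alpha,\beta>0$ so that $M_j^0=M_j$ for $j=m-2$ and $j=m-1$.

The set $\{\psi>\psi_0\}$ equals $\{s\in[0,t):\psi(s)>\alpha(1-s/\beta)\}$, which is an interval. If it is empty, then $\psi=\psi_0$ almost everywhere. Otherwise, let $s_1\le s_2$ be its endpoints. Then $(s-s_1)(s-s_2)(\psi^d-\psi_0^d)\le0$ for all $s\ge0$, and we integrate this against $s^{m-2}$. In both cases $M_m\le M_m^0$, and hence
\[
\frac{M_mM_{m-2}}{M_{m-1}^2}\le\frac{m(m+d)}{(m-1)(m+d+1)} .
\]
By \eqref{eq:chi}, $\chi'\le(d+1)/(m+d+1)=1/2$, which proves \eqref{eq:half}.

Now couple $(L_k)$ with a stationary copy $(L_k')$, using the same $\Gamma$ and the quantile coupling of the next levels. By stochastic monotonicity and \eqref{eq:half}, the expected distance is at least halved at each step. Thus $E|L_k-L_k'|\le(d+1)2^{-k}$.

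The Gamma$(m,1)$ density is unimodal and bounded by one, so a shift by $\delta$ changes it by at most $|\delta|$ in TV. In the last step, we can therefore make the two values of $t$ agree except with probability $E|L_k-L_k'|$. When they agree, we use the same point of $K_t$. This proves (a).

\medskip
\noindent{\bf Part (b).} Rescale so that \eqref{eq:norm} holds, and take $k=\lceil\log_2\{2(d+1)/\varepsilon\}\rceil$. By convexity, \eqref{eq:norm} and \eqref{eq:tail},
\[
[0,\min(1,t)/(4m)]^{d+m}\subset K_t\subset[0,\max(1,t)]^{d+m}.
\]
Let $\gamma=\varepsilon/\{8(k+1)\}$, and clip each of the $k+1$ variables $\Gamma$ to $[\gamma,m/\gamma]$. This changes the run with probability at most $2(k+1)\gamma=\varepsilon/4$. Since each new level lies in $[0,t]$, every $t$ that occurs then lies in $[\gamma,(k+1)m/\gamma]$. The aspect ratios of the corners $K_t$ are thus polynomial in $d/\varepsilon$.

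A membership query for $K_t$ costs one evaluation of $V$. Draw each of the $k+1$ points by Theorem~\ref{thm:body}, with accuracy $2\gamma$, at a cost of $O(d\log^2(d/\varepsilon))$ evaluations. The total TV error is at most $\varepsilon/2+\varepsilon/4+\varepsilon/4$. \qed

\section{Proof of Theorem 4}

The rescaling to \eqref{eq:norm} changes $Z$ by a known factor, so we assume \eqref{eq:norm}.

\medskip
\noindent{\bf Sampling the proposals.} For $0<a\le1$, the map $u\mapsto u^{1/a}$ is convex and increasing in each coordinate. Hence $V_a$ in \eqref{eq:Va} is convex and nondecreasing. By \eqref{eq:norm}, \eqref{eq:tail} and the inequality $a2^{1/a}>1$, it satisfies \eqref{eq:rR} with $r=1/(2d)$ and $R=2$. So $q_a$ can be sampled by Theorem~\ref{thm:fun}. If $V$ takes only the values $0$ and $\infty$, so does $V_a$, and Theorem~\ref{thm:body} applies.

\medskip
\noindent{\bf The first proposal.} On $[0,(2d)^{-a}]^d$ we have $V_a\le a$, so $a^dZ(a)\ge e^{-a}(2d)^{-ad}$. If $ad\le1/2$, then \eqref{eq:tail} gives
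\[
a^dZ(a)\le1+d\int_1^\infty s^{d-1}e^{-as^{1/a}}ds=1+ad\int_1^\infty x^{ad-1}e^{-ax}dx\le1+2d\sqrt a,
\]
where we used $x^{ad-1}\le x^{-1/2}$. Since $a_0\le\varepsilon^2/(64d^2)$, it follows that
\begin{equation}
\label{eq:a0}
|\log\{a_0^dZ(a_0)\}|\le\varepsilon/4 .
\end{equation}

\medskip
\noindent{\bf Spacing of the proposals.} By \eqref{eq:tail}, $Z(a)$ is finite for all $a>0$. Hence $\zeta(a)=\log Z(a)$ is smooth and convex, with $\zeta'(a)=E_{q_a}H$. The function $y\mapsto V(e^y)$ is convex, so its perspective $(w,a)\mapsto aV(e^{w/a})$ is jointly convex. Marginals of log-concave functions are log-concave (Pr\'ekopa, 1973). Therefore
\[
a^dZ(a)=\int_{\R^d}\exp\Big\{\sum_iw_i-aV(e^{w/a})\Big\}dw
\]
is log-concave in $a$, that is, $\zeta''(a)\le d/a^2$. For $a=a_k$ and $b=a_{k+1}$, this gives
\begin{equation}
\label{eq:skl}
\KL(q_a\|q_b)+\KL(q_b\|q_a)=(b-a)\{\zeta'(b)-\zeta'(a)\}\le\frac{d(b-a)^2}{ab}\le1 .
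\end{equation}

\medskip
\noindent{\bf Variance of the estimator.} Suppose first that all draws are exact, and let $\bar a=(a+b)/2$. Then $EA_k=Z(\bar a)/Z(a)$ and $EB_k=Z(\bar a)/Z(b)$, so $\prod_k(EA_k/EB_k)=Z/Z(a_0)$. For a single term of either average, the ratio of the second moment to the squared mean is
\[
\exp\{\zeta(a)+\zeta(b)-2\zeta(\bar a)\}\le\exp\big[(b-a)\{\zeta'(b)-\zeta'(a)\}/2\big]\le e^{1/2}<2,
\]
by convexity of $\zeta$ and \eqref{eq:skl}. By independence, each of $\prod_kA_k$ and $\prod_kB_k$ has relative variance at most $(1+1/N)^n-1\le2n/N$.

By Chebyshev's inequality, both products are within relative error $\varepsilon/10$ of their means, except with probability $400n/(N\varepsilon^2)\le1/10$. On this event, \eqref{eq:a0} gives $|\log(\widehat Z/Z)|\le\varepsilon/2$, and so $|\widehat Z/Z-1|\le\varepsilon$.

Finally, replace each of the $2nN=O(d\varepsilon^{-2}\log^2(d/\varepsilon))$ exact draws by an independent draw with TV error $1/(40nN)$. This adds at most $1/20$ to the failure probability. Each draw costs $O(d\log^3(d/\varepsilon))$ queries, or $O(d\log^2(d/\varepsilon))$ for a convex corner, and one more query gives the value of $H$. \qed

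\section{Proof of Theorem 5}

{\bf Part (a).} For $b\in\{0,\dots,13\}^d$, let $K_b=\prod_i[0,e^{b_i}]$ and
\[
E_b=\Big\{x\in K_b:\sum_i(b_i-\log x_i)\le2d\Big\}.
\]
Under the uniform law on $K_b$, the sum has mean $d$. By Markov's inequality, $E_b$ has probability at least $1/2$, so on input $K_b$ the algorithm outputs a point of $E_b$ with probability at least $1/4$.

If $x\in E_b$, the numbers $b_i-\lceil\log x_i\rceil$ are nonnegative integers with sum at most $2d$. So a fixed $x$ lies in $E_b$ for at most $\binom{3d}{d}\le7^d$ vectors $b$. Once its random choices are fixed, the algorithm has at most $2^Q$ possible outputs. Averaging over $b$ gives $1/4\le2^Q7^d/14^d$, that is, $Q\ge d-2$.

\medskip
\noindent{\bf Part (b).} In this proof, set
\[
m=\lceil2\log_2(d/\varepsilon)\rceil,\qquad k=\lfloor d/(m+1)\rfloor,\qquad\eta=18\varepsilon m^2/k .
\]
If $C$ is large enough, then $k\ge d/(4m)$ and $\eta\le1/4$. Also, $\eta\ge18\varepsilon/d$, so $2^m\eta^2\ge20$.

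Assign a bit $b_s\in\{0,1\}$ to each sign vector $s\in\{-1,1\}^m$, and let $\bar b$ be the average of the bits. For $y\in[-1,1]^m$, define
\[
f_b(y)=2\sum_{i=1}^m(y_i)_+-b_{\mathrm{sgn}(y)}\min_i|y_i| ,
\]
where the last term is zero if some $y_i=0$. This function is continuous and piecewise linear, with $-1\le f_b\le2m$. Its partial derivatives lie in $\{0,1,2\}$, so it is nondecreasing.

It is also convex. It is convex on each orthant, because $\min_i|y_i|$ is concave there. Near a point at which exactly one coordinate $y_i$ vanishes, it is a linear function of the other coordinates plus a function of $y_i$. The latter has constant slope at most $1$ to the left of $0$, and constant slope at least $1$ to the right. So $f_b$ is convex on every segment that meets the coordinate hyperplanes one at a time, and by continuity on all segments.

It follows that
\[
B_b=\{(x,t)\in[0,2]^m\times\R_+:t+f_b(x-\one)\le2m+1\}
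\]
is a convex corner with $[0,1]^{m+1}\subset B_b\subset[0,2m+2]^{m+1}$. For uniform $y$, we have $E(y_i)_+=1/4$, and $\min_i|y_i|$ has mean $1/(m+1)$ and is independent of the signs. Hence
\[
|B_b|=2^m\Big(\frac{3m}2+1+\frac{\bar b}{m+1}\Big).
\]
Let $K_b=B_b^k\times[0,1]^{d-k(m+1)}$. Then $\log|K_b|$ is a function of $\bar b\in[0,1]$ with derivative at least $k/(6m^2)$.

Let $P_+$ and $P_-$ be the laws under which the bits are independent with means $1/2+\eta$ and $1/2-\eta$, respectively. Under either law, Chebyshev's inequality shows that $\bar b$ is within $\eta/2$ of its mean, except with probability $1/(2^m\eta^2)\le1/20$. On these two events, the log-volumes differ by at least
\[
k\eta/(6m^2)=3\varepsilon>\log\{(1+\varepsilon)/(1-\varepsilon)\}.
\]
Thresholding the output of the algorithm thus gives a test between $P_+$ and $P_-$ with both error probabilities at most $3/10$.

We now simulate the membership oracle by reading bits. The value $f_b(y)$ depends on at most one bit, and is nonincreasing in that bit. So the answer to a query for $K_b$ either does not depend on $b$, or is the conjunction of a known set of bits. If one of these bits has already been found to be zero, the answer is known. Otherwise, read the unread ones in turn, stopping at the first zero.

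At most $Q$ zeros are read in total. Under $P_+$, each newly read bit is zero with conditional probability at least $1/4$, so the expected number of bits read is at most $4Q$. The divergence between the two laws of one bit is
\[
2\eta\log\frac{1+2\eta}{1-2\eta}\le16\eta^2 .
\]
By the chain rule, the laws under $P_+$ and $P_-$ of the full record, consisting of the algorithm's random choices and the bits read, have divergence at most $64Q\eta^2$.

The test shows that these two laws are at TV distance at least $2/5$. Pinsker's inequality then gives $64Q\eta^2\ge8/25$. Therefore
\[
Q\ge\frac1{200\eta^2}=\frac{k^2}{200\cdot18^2\,\varepsilon^2m^4}\ge\frac{c\,d^2}{\varepsilon^2\log^6(d/\varepsilon)} ,
\]
which proves (b). \qed

\section*{References}
\begingroup
\small
\setlength{\parindent}{-1.5em}
\setlength{\leftskip}{1.5em}
\setlength{\parskip}{3pt}

\noindent\hspace*{-1.5em}Ascolani, F., Lavenant, H. and Zanella, G. (2024). Entropy contraction of the Gibbs sampler under log-concavity. arXiv:2410.00858.

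Bobkov, S. G. and Nazarov, F. L. (2003). On convex bodies and log-concave probability measures with unconditional basis. In {\it Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 1807, 53--69. Springer.

Boender, C. G. E. et al. (1991). Shake-and-bake algorithms for generating uniform points on the boundary of bounded polyhedra. {\it Oper. Res.} 39, 945--954.

Borell, C. (1973). Complements of Lyapunov's inequality. {\it Math. Ann.} 205, 323--331.

Chen, Q., Liu, J., Qin, M., Schulman, L. J., Song, F., Yao, P. and Zhao, M. (2026). A tale of two walks: from Kac to KMP and back. arXiv:2609.38044.

Cousins, B. and Vempala, S. (2018). Gaussian cooling and $O^*(n^3)$ algorithms for volume and Gaussian volume. {\it SIAM J. Comput.} 47, 1237--1273.

Dyer, M. and Frieze, A. (1988). On the complexity of computing the volume of a polyhedron. {\it SIAM J. Comput.} 17, 967--974.

Dyer, M., Frieze, A. and Kannan, R. (1991). A random polynomial-time algorithm for approximating the volume of convex bodies. {\it J. ACM} 38, 1--17.

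Fernandez V, M. (2026). Improved $\ell_0$-isoperimetry for convex bodies via mass transport. arXiv:2608.27854.

Ge, R., Lee, H. and Lu, J. (2020). Estimating normalizing constants for log-concave distributions: algorithms and lower bounds. In {\it Proc. 52nd ACM Symposium on Theory of Computing}.

Gromov, M. (1986). Isoperimetric inequalities in Riemannian manifolds. Appendix I to V. D. Milman and G. Schechtman, {\it Asymptotic Theory of Finite Dimensional Normed Spaces}. Springer.

Huber, M. (2015). Approximation algorithms for the normalizing constant of Gibbs distributions. {\it Ann. Appl. Probab.} 25, 974--985.

Jia, H., Laddha, A., Lee, Y. T. and Vempala, S. (2026). Reducing isotropy and volume to KLS: faster rounding and volume algorithms. Preprint version, arXiv:2008.02146.

Klartag, B. (2009). A Berry-Esseen type inequality for convex bodies with an unconditional basis. {\it Probab. Theory Related Fields} 145, 1--33.

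Knothe, H. (1957). Contributions to the theory of convex bodies. {\it Michigan Math. J.} 4, 39--52.

Kook, Y. and Vempala, S. (2025). Sampling and integration of logconcave functions by algorithmic diffusion. In {\it Proc. 57th ACM Symposium on Theory of Computing}.

Kook, Y. and Vempala, S. (2026a). Spectral gaps of hit-and-run and coordinate hit-and-run. arXiv:2608.16878.

Kook, Y. and Vempala, S. (2026b). Thin-shell stability of Gaussian cooling: logconcave sampling with sesteric complexity from a cold start. arXiv:2609.15884.

Laddha, A. and Vempala, S. (2023). Convergence of Gibbs sampling: coordinate hit-and-run mixes fast. {\it Discrete Comput. Geom.} 70, 406--425.

Lee, Y. T., Sidford, A. and Vempala, S. (2018). Efficient convex optimization with membership oracles. In {\it Proc. 31st Conference on Learning Theory}.

Liu, Y. P., Peng, R., Stepin, A. and Tang, C. (2026). Near-optimal oracle bounds for isotropic rounding. arXiv:2610.06706.

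Loomis, L. H. and Whitney, H. (1949). An inequality related to the isoperimetric inequality. {\it Bull. Amer. Math. Soc.} 55, 961--962.

Lov\'asz, L. and Vempala, S. (2006). Simulated annealing in convex bodies and an $O^*(n^4)$ volume algorithm. {\it J. Comput. System Sci.} 72, 392--417.

Meng, X.-L. and Wong, W. H. (1996). Simulating ratios of normalizing constants via a simple identity: a theoretical exploration. {\it Statist. Sinica} 6, 831--860.

Natarovskii, V., Rudolf, D. and Sprungk, B. (2021). Quantitative spectral gap estimate and Wasserstein contraction of simple slice sampling. {\it Ann. Appl. Probab.} 31, 806--825.

Pr\'ekopa, A. (1973). On logarithmic concave measures and functions. {\it Acta Sci. Math. (Szeged)} 34, 335--343.

Rademacher, L. and Vempala, S. (2008). Dispersion of mass and the complexity of randomized geometric algorithms. {\it Adv. Math.} 219, 1037--1069.

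Roy, V. and Evangelou, E. (2018). Selection of proposal distributions for multiple importance sampling. arXiv:1805.00829.

Vempala, S. (2026). A nearly quadratic lower bound for linear optimization over convex bodies in the membership oracle model. arXiv:2609.30215.

\endgroup
\end{document}
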